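\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\def\cP{\mathcal{P}}
\def\mf{\mathfrak}
\def\geq{\geqslant}
\def\leq{\leqslant}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\law}{law}

\title{The Bernoulli property for homogeneous systems\\ via small random perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kanigowski proved that a left translation on the quotient of a semisimple Lie group by an irreducible lattice is Bernoulli as soon as it is $K$. We give a short and elementary proof. Inserting small random group elements between the iterates of the translation makes past and future almost independent, yet hardly changes their joint law. The proof needs no matching of unstable manifolds, no decay of correlations and no spectral gap. It applies to every lattice in a Lie group with perfect Lie algebra.
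\end{abstract}
\tableofcontents

\section{Introduction}
An automorphism of a probability space is \emph{Bernoulli} if it is isomorphic to the shift of an independent process. It has the \emph{$K$ property} if all its non-trivial factors have positive entropy. The first property implies the second. The converse is false, \cite{Orn73}, even for diffeomorphisms, \cite{Katok}, but it holds in many algebraic and geometric settings. Early instances are due to Katznelson, \cite{Katz}, for toral automorphisms, and to Ornstein and Weiss, \cite{OW}, for geodesic flows.

Dani conjectured that the converse holds for a translation $L_g$ on a homogeneous space. He proved this when $\Ad(g)$ is diagonalizable on the center space, \cite{Dani1}, \cite{Dani2}. If there are Jordan blocks, orbits drift apart polynomially along the center and the method of \cite{OW} breaks down. This case was settled by Kanigowski.

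\begin{theorem}[Kanigowski, \cite{Kan}]\label{thm:main1}
Let $\Gamma$ be an irreducible lattice in a semisimple Lie group $G$, and let $\mu$ be the invariant probability measure on $G/\Gamma$. Every left translation $L_g$ of $(G/\Gamma,\mu)$ with the $K$ property is Bernoulli.
\end{theorem}

The proof in \cite{Kan} starts from exponential mixing, which for general irreducible lattices rests on deep spectral gap theorems (see \cite{KS}). Following \cite{KM}, it deduces effective equidistribution of unstable leaves. It then packs the space with small cubes, cuts two unstable leaves along these cubes and matches the pieces by holonomies, controlling the Jacobians. Dolgopyat, Kanigowski and Rodriguez Hertz, \cite{DKRH}, combined this scheme with Pesin theory to show that exponentially mixing volume preserving diffeomorphisms of compact manifolds are Bernoulli. See \cite{Mal} and \cite{Dou} for later work in this direction.

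We give a proof of Theorem \ref{thm:main1} which uses none of these steps. Besides Ornstein's criterion, it quotes only the Shannon--McMillan theorem, Pinsker's inequality and textbook facts on Lie groups. Irreducibility plays no role, and semisimplicity enters only through the identity $\mf g=[\mf g,\mf g]$. So we obtain the following statement, which allows compact factors, an infinite center, and groups such as $SL(n,\mathbb R)\ltimes\mathbb R^n$, $n\geq2$.

\begin{theorem}\label{thm:perfect}
Let $\Gamma$ be a lattice in a Lie group $G$ whose Lie algebra satisfies $\mf g=[\mf g,\mf g]$. Every left translation of $(G/\Gamma,\mu)$ with the $K$ property is Bernoulli.
\end{theorem}

The idea is to replace $g^k$ by a product $h=b_kg\cdots b_1gb_0$ in which the $b_i$ are close to the identity. For each \emph{fixed} $h$, one measure preserving change of variable shows that the past of $x$ and the future of $hx$ have almost the same joint law as the past of $x$ and the future of $g^kx$. For \emph{random} $h$, the points $x$ and $hx$ are almost independent. The first fact replaces the matching. The second follows in a few lines from exponential mixing when that is available (Remark \ref{rem:em}), but we prove it directly.

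Several ingredients are borrowed. Working at a polynomially small scale, at the price of a short initial stretch of time, is the idea of \cite{Kan}. The independence property we prove is modelled on the almost weak Bernoulli property of \cite{Katz}, and summing boundary effects along an orbit goes back to \cite{OW}. Mixing times of noisy maps are studied, by means of decay of correlations, in \cite{FNW} and \cite{FI}. Deducing almost invariance from a small entropy increment is standard for random walks, \cite{KV}, \cite{BDKY}. Lemma \ref{lem:SK} is the commutator argument of Solovay and Kitaev (see \cite{DN}, and \cite{Kup} for perfect groups). Dolgopyat, \cite{Dol}, found that argument independently and used it to prove rapid mixing of compact group extensions; see also \cite{Var}. Our Lemma \ref{lem:poin} is a non-compact relative of his estimate.

\medskip
\textbf{Outline of the paper:} Section \ref{sec:bas} fixes notation and restates the theorem. Section \ref{sec:pr} contains two lemmas and the statement that random perturbations equidistribute quickly (Proposition \ref{prop:mix}). The theorem is deduced in Section \ref{sec:vwb}, and Proposition \ref{prop:mix} is proved in Section \ref{sec:mix}.

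\section{Basic definitions}\label{sec:bas}
From now on $G$ is a connected Lie group of dimension $D\geq1$ with $\mf g=[\mf g,\mf g]$ (for disconnected groups see Remark \ref{rem:disc}). We fix a lattice $\Gamma$ and $g\in G$, and put $M=G/\Gamma$ and $\Psi=L_g$. The Haar measure $m$ of $G$ is bi-invariant, and we normalize it so that it projects locally to $\mu$. For functions and measures, $\|\cdot\|$ is the $L^1(\mu)$ norm and the total variation norm, respectively. Constants $C,c>0$ may change from line to line. They may depend on $G$, $\Gamma$, $g$, and on a partition or compact set fixed beforehand. Any other dependence is shown by a subscript.

\subsection{Very weak Bernoulli partitions}
For a finite partition $\cP$ of $M$, let $\cP(x)$ be the atom containing $x$, and let
$$
\cP_a^b(x)=\big(\cP(g^ix)\big)_{a\leq i<b}.
$$
The $\bar d$ distance between two laws on words of the same length is the minimum, over all couplings, of the expected proportion of places at which the words differ.

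\begin{definition}\label{def:vwb}
The partition $\cP$ is \emph{very weak Bernoulli} (VWB) if for every $\epsilon>0$ there is $N$ such that for all $r\geq1$
$$
\sum_A\mu(A)\,\bar d\big(\law(\cP_0^N\mid A),\law(\cP_0^N)\big)<\epsilon,
$$
where $A$ runs over the level sets of $\cP_{-r}^0$.
\end{definition}

\begin{theorem}[Ornstein, \cite{Orn74}; see also \cite{OW}]\label{thm:orn}
If an increasing sequence of finite VWB partitions generates the $\sigma$-algebra, then $\Psi$ is isomorphic to a Bernoulli shift, possibly of infinite entropy. If the entropy is finite, the alphabet can be taken finite.
\end{theorem}

\subsection{Preliminaries on Lie groups}
Fix an inner product on $\mf g$. It gives every connected Lie subgroup $F$, taken with its own Lie group topology, a right invariant Riemannian metric. Let $|a|_F$ be the distance in $F$ from $a$ to the identity, and let $F(t)=\{a\in F:|a|_F\leq t\}$. These balls are compact and symmetric, and $F(s)F(t)=F(s+t)$. We write $|a|=|a|_G$, so that $|a|\leq|a|_F$. If $x$ normalizes $F$, then conjugation by $x$ multiplies $|\cdot|_F$ by at most the norm of $\Ad(x)$ on the Lie algebra of $F$.

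Write $\mf g=\mf g^+\oplus\mf g^0\oplus\mf g^-$, where the summands correspond to the eigenvalues of $\Ad(g)$ of modulus $>1$, $=1$ and $<1$. Let $G^+$, $G^-$, $G^{cs}$ be the connected subgroups with Lie algebras $\mf g^+$, $\mf g^-$, $\mf g^0\oplus\mf g^-$, and denote their lengths by $|\cdot|_+$, $|\cdot|_-$, $|\cdot|_{cs}$. By the Jordan normal form, for $i\geq0$, $u\in G^\pm$ and $p\in G^{cs}$,
\begin{equation}\label{eq:growth}
|g^{\mp i}ug^{\pm i}|_\pm\leq Ce^{-ci}|u|_\pm,\qquad |g^ipg^{-i}|_{cs}\leq C(1+i)^{D-1}|p|_{cs}.
\end{equation}
The product map $G^{cs}\times G^+\to G$ has a smooth, hence Lipschitz, local inverse near the identity, and the distance from $bp$ to $p$ is $|b|$. So whenever $|b|$ and $|p|_{cs}$ are small enough,
\begin{equation}\label{eq:swap}
bp=qpv\quad\text{with } q\in G^{cs},\ v\in G^+,\ |q|_{cs}+|v|_+\leq C|b|.
\end{equation}

\subsection{Homogeneous systems}
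Let $H$ be the group generated by $G^+$ and $G^-$. It is the connected Lie subgroup whose Lie algebra is generated by $\mf g^+$ and $\mf g^-$. This algebra is an ideal, because $[\mf g^0,\mf g^\pm]\subset\mf g^\pm$. Hence $H$ is normal and $H\Gamma$ is a subgroup of $G$. We prove Theorems \ref{thm:main1} and \ref{thm:perfect} in the following form.

\begin{theorem}\label{thm:main2}
The following are equivalent:
(i) $\Psi$ has the $K$ property;
(ii) $H\Gamma$ is dense in $G$;
(iii) $\Psi$ is isomorphic to a Bernoulli shift on a finite alphabet.
\end{theorem}

The link between (i) and (ii) goes back to Dani, \cite{Dani1}. If $G$ is semisimple and $\mf g^+\neq\{0\}$, then $H$ is a closed non-compact normal subgroup, so (ii) holds for every irreducible lattice. Thus the version of Theorem \ref{thm:main1} in \cite{Kan} which assumes only $\mf g^+\neq\{0\}$ is also covered.

\begin{remark}\label{rem:disc}
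Suppose that $G$ is disconnected and $\Psi$ is $K$. The space $M$ has finitely many components, which $\Psi$ permutes, and all powers of $\Psi$ are ergodic. So $M$ is connected and equals $G^\circ/(\Gamma\cap G^\circ)$. The arguments below apply unchanged to this quotient, since they require of $g$ only that it normalize $G^\circ$ and preserve $\mu$.
\end{remark}

\subsection{Partitions of $M$}\label{sec:par}
Call a finite partition $\cP$ \emph{regular} if
\begin{equation}\label{eq:reg}
\mu\{x:\cP\text{ is not constant on }G(t)x\}\leq Ct\quad\text{for all }t>0.
\end{equation}
Let $\varphi:M\to\mathbb R$ be $1$-Lipschitz for the quotient metric. For the partition into $\{\varphi<s\}$ and $\{\varphi\geq s\}$, the set in \eqref{eq:reg} lies in $\{s-t\leq\varphi<s+t\}$. So this partition is regular whenever the monotone function $s\mapsto\mu\{\varphi<s\}$ is differentiable at $s$, which is the case for almost every $s$. Finite joins of regular partitions are regular. Taking for $\varphi$ the distances to a countable dense set of points, we obtain an increasing sequence of regular partitions which generates the $\sigma$-algebra.

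\section{Preliminary results on homogeneous spaces}\label{sec:pr}
\subsection{Entropy}
The following facts are well known. We include the usual volume argument, which goes back to Kushnirenko.

\begin{lemma}\label{lem:ent}
If $\Psi$ is ergodic, its entropy is finite. If $\Psi$ is $K$, then $H\Gamma$ is dense.
\end{lemma}
\begin{proof}
Suppose that $t_n\to0$ and that $\cP_0^n$ is constant on $G(t_n)x$ for all $x$ outside a set of measure $o(1)$. On a fixed compact set we have $\mu(G(t_n)x)\geq ct_n^D$, so the Shannon--McMillan theorem gives
$$
h_\mu(\Psi,\cP)\leq D\liminf_{n\to\infty}\tfrac1n\log(1/t_n).
$$
If $\cP$ is regular, we may take $t_n=\Lambda^{-n}$ for any $\Lambda>\max(1,\|\Ad(g)\|)$. Hence $h_\mu(\Psi)\leq D\log\Lambda$.

Suppose that $H\Gamma$ is not dense. Then $\varphi(x)=\inf\{|a|:ax\in\overline{H\Gamma}/\Gamma\}$ is non-constant and $1$-Lipschitz, and it is $H$-invariant because $H$ is normal. It yields a regular partition $\cP$ into two $H$-invariant sets of positive measure. By \eqref{eq:swap}, a small $b\in G$ lies in $qH=Hq$ for some $q\in G^{cs}$ with $|q|_{cs}\leq C|b|$. Then $\cP(g^ibx)=\cP(g^iqg^{-i}\,g^ix)$. By \eqref{eq:growth} and \eqref{eq:reg} we may therefore take $t_n=n^{-D-1}$. So $h_\mu(\Psi,\cP)=0$, and $\Psi$ is not $K$.
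\end{proof}

\subsection{Chains}
A \emph{$\rho$-chain of length $k$} is a product
$$
h=b_k\,g\,b_{k-1}\,g\cdots b_1\,g\,b_0,\qquad b_0,\dots,b_k\in G(\rho).
$$
In a chain, the unstable errors can be moved to the right and all other errors to the left.

\begin{lemma}\label{lem:chain}
If $k\geq1$ and $k^D\rho$ is small enough, then every $\rho$-chain of length $k$ equals $pg^ku$ for some $p\in G^{cs}(Ck^D\rho)$ and $u\in G^+(C\rho)$.
\end{lemma}
\begin{proof}
We construct $q_i\in G^{cs}(C\rho)$ and $v_i\in G^+(C\rho)$, with $C$ as in \eqref{eq:swap}, such that $b_ig\cdots gb_0=p_ig^iu_i$, where
$$
p_i=q_i(gq_{i-1}g^{-1})\cdots(g^iq_0g^{-i}),\qquad u_i=(g^{-i}v_ig^i)\cdots(g^{-1}v_1g)v_0.
$$
Start with $b_0=q_0v_0$. Suppose that step $i<k$ is done, and put $p'=gp_ig^{-1}$. By \eqref{eq:growth}, $|p'|_{cs}=O(k^D\rho)$ is small, so \eqref{eq:swap} gives $b_{i+1}p'=q_{i+1}p'v_{i+1}$. Hence
$$
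b_{i+1}g\,p_ig^iu_i=q_{i+1}p'v_{i+1}\,g^{i+1}u_i=p_{i+1}g^{i+1}u_{i+1}.
$$
The bounds on $p=p_k$ and $u=u_k$ follow from \eqref{eq:growth}.
\end{proof}

\subsection{Equidistribution of random chains}
Let $\rho>0$ be small and put $\ell=\log(1/\rho)$. Let $\beta$ be the normalized restriction of $m$ to $G(\rho)$. A \emph{random chain} is a chain in which the $b_i$ are independent with law $\beta$. For $y\in M$, let $f_k^y$ be the density, with respect to $\mu$, of the point $hy$, where $h$ is a random chain of length $k$. Finally, let $\alpha=\log(4D+1)/\log(4/3)$.

\begin{proposition}\label{prop:mix}
Suppose that $H\Gamma$ is dense, and let $k=k(\rho)=\lceil\ell^{2\alpha+6}\rceil$. Then
$$
\int_M\|f_k^y-1\|\,d\mu(y)\longrightarrow0\quad\text{as }\rho\to0.
$$
\end{proposition}

The proof is given in Section \ref{sec:mix}.

\section{Proof of the VWB property}\label{sec:vwb}
\begin{proposition}[Main Proposition]\label{prop:main}
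Suppose that $H\Gamma$ is dense and $\cP$ is regular. There are integers $k=k_n=o(n)$ and numbers $\epsilon_n\to0$ such that for all $r\geq1$
$$
\big\|\law(\cP_{-r}^0,\cP_k^{k+n})-\law(\cP_{-r}^0)\times\law(\cP_k^{k+n})\big\|\leq\epsilon_n.
$$
\end{proposition}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
The implication (iii)$\Rightarrow$(i) is classical, and (i)$\Rightarrow$(ii) is in Lemma \ref{lem:ent}. Assume (ii) and let $\cP$ be regular. With $A$ as in Definition \ref{def:vwb}, Proposition \ref{prop:main} says that
$$
\sum_A\mu(A)\,\big\|\law(\cP_k^{k+n}\mid A)-\law(\cP_k^{k+n})\big\|\leq\epsilon_n.
$$
For each $A$, couple these two laws so that the words agree with the largest possible probability, and extend the coupling in any way to the first $k$ symbols. For $N=k+n$, the sum in Definition \ref{def:vwb} is then at most $k/N+\epsilon_n$, which tends to $0$ uniformly in $r$. So every regular partition is VWB. By Section \ref{sec:par} and Theorem \ref{thm:orn}, $\Psi$ is Bernoulli. Its entropy is finite by Lemma \ref{lem:ent}.
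\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $n$ be large, $\rho=n^{-3D}$ and $k=k(\rho)$. Then $k=o(n)$ and $k^D\rho\to0$. For $h\in G$, let $\lambda_h$ be the law of the pair
$$
\big(\cP_{-r}^0(x),\ \cP_0^n(hx)\big),
$$
where $x$ has law $\mu$. We must show that $\lambda_{g^k}$ is close to the product $\pi$ of its marginals.

Fix a $\rho$-chain $h$ of length $k$, and write $h=pg^ku$ as in Lemma \ref{lem:chain}. The point $z=ux$ also has law $\mu$. So $\lambda_h$ and $\lambda_{g^k}$ are, respectively, the laws of
$$
\big(\cP_{-r}^0(u^{-1}z),\ \cP_0^n(pg^kz)\big)\qquad\text{and}\qquad\big(\cP_{-r}^0(z),\ \cP_0^n(g^kz)\big).
$$
We bound the probability that these pairs differ one symbol at a time. By \eqref{eq:reg} and \eqref{eq:growth},
\begin{equation}\label{eq:key}
\|\lambda_h-\lambda_{g^k}\|\leq C\sum_{i\geq1}|g^{-i}ug^i|+C\sum_{0\leq i<n}|g^ipg^{-i}|\leq Cn^Dk^D\rho\leq Cn^{-D}.
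\end{equation}

Now let $h$ be a random chain. The map $(x,x')\mapsto(\cP_{-r}^0(x),\cP_0^n(x'))$ sends the measure $f_k^x(x')\,d\mu(x')\,d\mu(x)$ to the average of $\lambda_h$, and it sends $\mu\times\mu$ to $\pi$. Averaging \eqref{eq:key} therefore gives
$$
\|\lambda_{g^k}-\pi\|\leq Cn^{-D}+\int_M\|f_k^x-1\|\,d\mu(x).
$$
The right-hand side does not depend on $r$, and it tends to $0$ by Proposition \ref{prop:mix}.
\end{proof}

\begin{remark}\label{rem:em}
A reader who grants exponential mixing, as \cite{Kan} does, can skip Section \ref{sec:mix}. Suppose that correlations of $\phi,\psi\in C_c^\infty(M)$ at time $k$ are at most $Ce^{-ck}\mathcal S(\phi)\mathcal S(\psi)$ for a Sobolev norm $\mathcal S$. In the last paragraph of the proof use $h=bg^kb'$ with $k=\lceil\ell^2\rceil$, where $b,b'$ are independent and have as density a symmetric smooth bump rescaled to fit in $G(\rho)$. If $\phi_x$ is the density of $bx$, then $(x,hx)$ has density $(x,x')\mapsto\int\phi_x\cdot(\phi_{x'}\circ\Psi^k)\,d\mu$. For fixed $x$, the norm $\mathcal S(\phi_x)$ grows polynomially in $1/\rho$. So this density tends to $1$ pointwise, and hence in $L^1(\mu\times\mu)$ by Scheff\'e's lemma.
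\end{remark}

\section{Proof of Proposition \ref{prop:mix}}\label{sec:mix}
For $f\in L^1(\mu)$, $a\in G$ and $E\subset G$, put
$$
(af)(x)=f(a^{-1}x),\qquad\omega(f,E)=\sup_{a\in E}\|af-f\|.
$$
Then $\omega(f,E_1E_2)\leq\omega(f,E_1)+\omega(f,E_2)$. We first show that a function which is almost invariant under $G^+(1)$, $G^-(1)$ and $G(\rho)$ is almost constant. Then we use entropy to find a time at which the density of the random chain is such a function.

\subsection{Almost invariant functions}
\begin{lemma}[Solovay--Kitaev]\label{lem:SK}
Let $\Delta$ be a dense subgroup of $G$, and let $R\geq1$. There is a finite set $\Sigma\subset\Delta$ such that, for all small $\rho$, every $a\in G(R)$ can be written as
$$
a=b\,\sigma_1\cdots\sigma_n,\qquad b\in G(\rho),\quad\sigma_i\in\Sigma,\quad n\leq(4D+1)\ell^\alpha,
$$
with all prefixes $\sigma_1\cdots\sigma_i$ in $G(R+2)$.
\end{lemma}
\begin{proof}
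In this proof constants depend only on $G$ and its metric. Fix a small $t_0>0$ and let $t_{j+1}=t_j^{4/3}$. Choose a finite symmetric set $\Sigma\subset\Delta\cap G(R+1)$ which comes within $t_0$ of every point of $G(R)$. We claim that every $a\in G(R)$ is within $t_j$ of a word in $\Sigma$ of length at most $(4D+1)^j$ whose prefixes lie in $G(R_j)$, where $R_j=R+1+C\sum_{i<j}\sqrt{t_i}$. As $t_0$ is small, $R_j\leq R+2$. The lemma then follows by taking the least $j$ with $(4/3)^j\geq\ell$.

The claim holds for $j=0$. Assume it for $j$, put $t=t_j$, and let $w$ be a word it provides for $a$. Since $\mf g=[\mf g,\mf g]$, we can fix a basis of $\mf g$ consisting of brackets. Expanding $\log(aw^{-1})=O(t)$ in this basis, we get
$$
\log(aw^{-1})=\sum_{i=1}^D[X_i,Y_i]\quad\text{with}\quad X_i,Y_i=O(\sqrt t).
$$
Let $u_i,v_i$ be words which the claim provides for $\exp X_i$, $\exp Y_i$, and let $w'=\prod_{i=1}^Du_iv_iu_i^{-1}v_i^{-1}$. We have $\log u_i=X_i+O(t)$ and $\log v_i=Y_i+O(t)$, so the Campbell--Hausdorff formula gives
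$$
\log w'=\sum_{i=1}^D[X_i,Y_i]+O(t^{3/2}).
$$
By right invariance, $a$ is within $Ct^{3/2}\leq t_{j+1}$ of the word $w'w$, which has length at most $(4D+1)^{j+1}$. For any word $v$, a prefix of $v^{-1}$ equals $v^{-1}$ times a (possibly empty) prefix of $v$. Hence each prefix of $w'w$ is a product of at most $4D$ elements $u_i^{\pm1},v_i^{\pm1}\in G(C\sqrt t)$, followed by an element of $G(R_j)$. This proves the claim for $j+1$.
\end{proof}

\begin{lemma}\label{lem:poin}
Suppose that $H\Gamma$ is dense, and let $\Omega\subset M$ be compact. For all small $\rho$ and all $f\in L^1(\mu)$,
$$
\int_{\Omega^2}|f(x)-f(x')|\,d\mu(x)\,d\mu(x')\leq C\ell^\alpha\eta,\quad\text{where }\eta=\omega\big(f,\,G^+(1)\cup G^-(1)\cup G(\rho)\big).
$$
\end{lemma}
\begin{proof}
The compact symmetric set $G^+(1)\cup G^-(1)$ generates $H$. By Baire's theorem one of its powers has interior in $H$, so a higher power contains $H(1)$. Thus $\omega(f,H(1))\leq C\eta$.

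To make use of $\Gamma$ we pass to right translations. View functions on $M$ as right $\Gamma$-invariant functions on $G$, and put
$$
I_R(a)=\int_{G(R)}|f(xa)-f(x)|\,dm(x).
$$
Then $I_R(a\gamma)=I_R(a)$ for $\gamma\in\Gamma$, and by telescoping
\begin{equation}\label{eq:tel}
I_R(a_1\cdots a_n)\leq\sum_{i=1}^nI_{R+|a_1\cdots a_{i-1}|}(a_i).
\end{equation}
We claim that
\begin{equation}\label{eq:right}
I_R(a)\leq C_R\,\eta\quad\text{for }a\in H(1)\cup G(\rho).
\end{equation}
Let $(F,t)$ be $(H,1)$ or $(G,\rho)$, and let $m_F$ be a right Haar measure on $F$. Take an integer $\kappa\geq1+\sup_{x\in G(R)}\|\Ad(x)\|$ and define
$$
\psi(x)=\frac1{m_F(F(t))}\int_{F(\kappa t)}|f(hx)-f(x)|\,dm_F(h).
$$
We have $\omega(f,F(\kappa t))\leq C\kappa\eta$, and $m_F(F(\kappa t))/m_F(F(t))$ is bounded for $t\leq1$. Hence $\|\psi\|\leq C_R\eta$. Let $x\in G(R)$ and $a,h\in F(t)$. Since $F$ is normal, $hxa=h'x$ with $h'=h\cdot xax^{-1}\in F(\kappa t)$. Averaging the inequality
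$$
|f(xa)-f(x)|\leq|f(hxa)-f(xa)|+|f(h'x)-f(x)|
$$
over $h\in F(t)$, we get $|f(xa)-f(x)|\leq\psi(xa)+\psi(x)$. Integrating over $x\in G(R)$ gives \eqref{eq:right}, because the projection $G(R+1)\to M$ has fibers of bounded cardinality.

By \eqref{eq:tel} and \eqref{eq:right}, $I_R(\sigma)\leq C_{R,\sigma}\eta$ for all $R$ and all $\sigma\in H\Gamma$. Now fix $R\geq1$ so that the image of $G(R)$ in $M$ contains $\Omega$. Apply Lemma \ref{lem:SK} to $\Delta=H\Gamma$ and the radius $2R$. The finite set $\Sigma$ does not depend on $\rho$ or $f$, so for every $a\in G(2R)$
$$
I_R(a)\leq I_R(b)+\sum_{i=1}^nI_{3R+3}(\sigma_i)\leq C\ell^\alpha\eta.
$$
The integral in the lemma is at most $\int_{G(2R)}I_R(a)\,dm(a)$, as the substitution $x'=xa$ shows.
\end{proof}

\subsection{Entropy along the random chain}
For a bounded probability density $f$ on $M$, put $\Ent f=\int f\log f\,d\mu\geq0$ and $\bar f=\int bf\,d\beta(b)$. Pinsker's inequality states that $\int f\log(f/f')\,d\mu\geq\frac12\|f-f'\|^2$ for probability densities $f,f'$.

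\begin{lemma}\label{lem:pinsker}
We have $\Ent\bar f\leq\Ent f$ and
$$
\|\bar f-f\|+\omega(\bar f,G(\rho))\leq C\big(\Ent f-\Ent\bar f\big)^{1/2}.
$$
\end{lemma}
\begin{proof}
Let $\theta(b)=\|bf-\bar f\|$. Since $\Ent(bf)=\Ent f$, Pinsker's and Jensen's inequalities give
$$
\Ent f-\Ent\bar f=\iint bf\log\frac{bf}{\bar f}\,d\mu\,d\beta(b)\geq\frac12\Big(\int\theta\,d\beta\Big)^2.
$$
For $a,b\in G(\rho/2)$ we have $\|af-f\|=\|baf-bf\|\leq\theta(ba)+\theta(b)$. Average over $b$ and use $m(G(\rho))\leq Cm(G(\rho/2))$. This yields
$$
\omega(f,G(\rho))\leq2\omega(f,G(\rho/2))\leq C\int\theta\,d\beta.
$$
Finally, $\|\bar f-f\|\leq\omega(f,G(\rho))$, and therefore $\omega(\bar f,G(\rho))\leq3\omega(f,G(\rho))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mix}]
Fix a compact set $\Omega\subset M$. For small $\rho$ and $y\in\Omega$, the density $f_0^y$ equals $1/m(G(\rho))$ on $G(\rho)y$, so $\Ent f_0^y\leq C\ell$. Since $f_i^y=\overline{gf_{i-1}^y}$, the non-negative sequence $\Ent f_i^y$ is non-increasing. By \eqref{eq:growth} there is a positive integer $j\leq C\ell$ with
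\begin{equation}\label{eq:j}
G^+(1)\subset g^jG(\rho)g^{-j},\qquad G^-(1)\subset g^{-j}G(\rho)g^j.
\end{equation}
The interval $[0,k]$ contains at least $ck/\ell$ non-overlapping intervals $[s-j-1,s+j]$ with $s$ an integer. So for one of them the entropy drop $\delta(y)^2:=\Ent f_{s-j-1}^y-\Ent f_{s+j}^y$, with $\delta(y)\geq0$, satisfies
\begin{equation}\label{eq:drop}
\int_\Omega\delta(y)^2\,d\mu(y)\leq C\ell^2/k.
\end{equation}

Let $y\in\Omega$ and $|i|\leq j$. By Lemma \ref{lem:pinsker},
$$
\|f_{s+i}^y-gf_{s+i-1}^y\|\leq C\delta(y),\qquad\omega(f_{s+i}^y,G(\rho))\leq C\delta(y).
$$
Telescoping the first bound gives $\|g^if_s^y-f_{s+i}^y\|\leq C\ell\,\delta(y)$. Together with the second, this gives
$$
\omega\big(f_s^y,g^{-i}G(\rho)g^i\big)=\omega\big(g^if_s^y,G(\rho)\big)\leq C\ell\,\delta(y).
$$
Take $i=-j,0,j$. By \eqref{eq:j}, Lemma \ref{lem:poin} applies to $f_s^y$ with $\eta\leq C\ell\,\delta(y)$. Integrating over $y$, and using \eqref{eq:drop} and the Cauchy--Schwarz inequality, we obtain
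$$
\int_{\Omega^3}|f_s^y(x)-f_s^y(x')|\,d\mu^3(x,x',y)\leq C\ell^{\alpha+2}k^{-1/2}\leq C/\ell.
$$

Every chain preserves $\mu$, so all three marginals of the measure $f_s^y(x)\,d\mu^3(x,x',y)$ equal $\mu$. This measure therefore gives mass at most $3\mu(M\setminus\Omega)$ to the complement of $\Omega^3$, and the same holds with $f_s^y(x')$ in place of $f_s^y(x)$. Also, $\|f_i^y-1\|$ is non-increasing in $i$. Hence
$$
\int_M\|f_k^y-1\|\,d\mu(y)\leq\int_M\|f_s^y-1\|\,d\mu(y)\leq\int_{M^3}|f_s^y(x)-f_s^y(x')|\,d\mu^3\leq\frac C\ell+6\mu(M\setminus\Omega).
$$
Let $\rho\to0$, and then let $\Omega$ exhaust $M$.
\end{proof}

\end{document}
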